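\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=150mm,top=27mm,bottom=27mm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Ext}{\mathcal E}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\bbb}{\mathfrak b}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\supp}{\operatorname{supp}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Sharp Strichartz estimates for cubic dispersion\\ on the two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

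\begin{abstract}
We solve the discrete restriction problem, for all exponents and up to a factor $N^\epsilon$, for every integer cubic polynomial in two variables whose cubic part has a Hessian without rational zeros. The critical exponent is $5$, whereas curvature alone cannot give more than $4$. In particular, we obtain the optimal Strichartz estimates for the Zakharov--Kuznetsov and Novikov--Veselov equations on $\T^2$. The same method gives the scale-invariant $L^{10}_tL^5_x$ estimate for the periodic Airy equation, with a logarithmic loss.
\end{abstract}

\section{Introduction}
\subsection{Background and main results}

Fix a polynomial $P\in\Z[x_1,x_2]$ of degree three, and let $C$ be its homogeneous cubic part. For a finitely supported sequence $\aaa=(a_n)_{n\in\Z^2}$, put
\[
\Ext\aaa(x,t):=\sum_{n\in\Z^2}a_n\,e(n\cdot x+P(n)t),\qquad (x,t)\in\T^2\times\T,
\]
where $e(y)=e^{2\pi iy}$ and $\T=\mathbb R/\Z$. Our standing assumption is that
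\begin{equation}\label{eq:hyp}
\Hess(v):=\det\big(\partial_i\partial_jC(v)\big)\neq0\qquad\text{for all }v\in\Q^2\setminus\{0\}.
\end{equation}
The quadratic form $\Hess$ has discriminant $-48\Delta$, where $\Delta$ is the discriminant of $C$. So \eqref{eq:hyp} says that $-3\Delta$ is not a perfect square. In particular, $C$ has no repeated factor.

Call a line \emph{flat} if it contains at least two points of $\Z^2$ and the restriction of $P$ to it is affine. Frequencies on such a line do not disperse. There are at most three flat lines, and there are none when $C$ is irreducible over $\Q$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:hyp}. Let $\aaa$ be supported in $[-N,N]^2$ and vanish on the flat lines. Then for every $\epsilon>0$,
\begin{equation}\label{eq:main}
\|\Ext\aaa\|_{L^5(\T^3)}\lesssim_{P,\epsilon}N^\epsilon\|\aaa\|_{\ell^2}.
\end{equation}
\end{theorem}

This determines the correct power of $N$ for every exponent. Let $K_p(N)$ be the supremum of $\|\Ext\aaa\|_{L^p(\T^3)}$ over all $\aaa$ supported in $[-N,N]^2$ with $\|\aaa\|_{\ell^2}=1$.

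\begin{corollary}\label{cor:all-p}
Assume \eqref{eq:hyp} and let $2\le p\le\infty$. Put $\sigma_p=\max(0,1-\frac5p)$ if there is no flat line, and $\sigma_p=\max(\frac12-\frac1p,1-\frac5p)$ otherwise. Then
\[
N^{\sigma_p}\lesssim_P K_p(N)\lesssim_{P,\epsilon}N^{\sigma_p+\epsilon}.
\]
\end{corollary}

Away from the flat lines, the upper bound follows from \eqref{eq:main}, by H\"older's inequality if $p<5$ and by the bound $\|\Ext\aaa\|_\infty\le(2N+1)\|\aaa\|_{\ell^2}$ if $p>5$. A flat line carries $O(N)$ frequencies, so interpolation between $L^2$ and $L^\infty$ bounds its contribution by $O(N^{1/2-1/p})$. Constant coefficients on the line produce a Dirichlet kernel and attain this. Finally, constant coefficients on the square, with or without the flat lines, give $|\Ext\aaa|\gtrsim N^2$ on a set of measure $\gtrsim N^{-5}$. This yields the lower bound $N^{1-5/p}$.

\medskip

We now place the result in context. For a polynomial of degree $k$ in $d$ variables, the discrete restriction problem asks whether
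\begin{equation}\label{eq:expected}
\|\Ext\aaa\|_{L^p(\T^{d+1})}\lesssim_\epsilon N^\epsilon\big(1+N^{\frac d2-\frac{d+k}p}\big)\|\aaa\|_{\ell^2},
\end{equation}
once any subvarieties that contribute more have been removed. The critical exponent is $2(d+k)/d$. Questions of this kind go back to Bourgain \cite{Bou93a,Bou93b}. For the paraboloid, \eqref{eq:expected} is a theorem of Bourgain and Demeter \cite{BD15}. For the parabola, Guth, Maldague and Wang \cite{GMW24} and Guo, Li and Yung \cite{GLY23} reduced the loss to a power of $\log N$. The exact power was found by Deng, Fan, Guo, Guo and Luo \cite{DFGGL26}, and independently by Li and Yung \cite{LY26}.

Much less is known when $k\ge3$. The case $d=1$, $P(n)=n^3$ is Bourgain's conjecture for the Airy equation, with critical exponent $8$. Bourgain proved it for $p\le6$. It was proved for $p\ge14$ by Hu and Li \cite{HL13}, for $p\ge12$ by Lai and Ding \cite{LD18}, and for $p\ge10$ by Hughes and Wooley \cite{HW22}. In higher dimensions, Henriot and Hughes \cite{HH18} used the circle method to obtain supercritical estimates for $n_1^k+\dots+n_d^k$. We know of no earlier polynomial of degree $k\ge3$ for which \eqref{eq:expected} was proved at the critical exponent. Theorem~\ref{thm:main} does this for $d=2$, $k=3$, under the assumption \eqref{eq:hyp}.

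The usual methods stop at $p=4$ in this case. An argument that uses only the nonvanishing of curvature applies equally to the paraboloid in $\Z^3$, for which every $p>4$ costs a power of $N$. Counting solutions with the divisor bound handles the fourth moment, but interpolating this with $L^\infty$ loses $N^{1/5}$ at $p=5$.

\medskip

Theorem~\ref{thm:main} has a Diophantine consequence. For a finite set $S\subset\Z^2$, let $J_m(S)$ be the number of solutions of
\[
\sum_{i=1}^m(n_i-n_{m+i})=0,\qquad\sum_{i=1}^m\big(P(n_i)-P(n_{m+i})\big)=0,\qquad n_1,\dots,n_{2m}\in S.
\]
For $m\ge3$ we have $J_m(S)\le(\#S)^{2m-5}\|\Ext 1_S\|_{L^5}^5$, which gives the following.

\begin{corollary}
Assume \eqref{eq:hyp}. If $S\subset\Z^2\cap[-N,N]^2$ avoids the flat lines and $m\ge3$, then
\[
J_m(S)\lesssim_{P,\epsilon}N^\epsilon(\#S)^{2m-\frac52}.
\]
\end{corollary}

The exponent is attained when $S$ is the square with the flat lines removed.

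We turn to dispersive equations. The linear parts of the Zakharov--Kuznetsov equation and of the zero-energy Novikov--Veselov equation are, after normalizing constants,
\begin{equation}\label{eq:pde}
u_t+\partial_{x_1}(\partial_{x_1}^2+\partial_{x_2}^2)u=0,\qquad\qquad u_t+\partial_{x_1}(\partial_{x_1}^2-3\partial_{x_2}^2)u=0.
\end{equation}
Up to a rescaling of time, they correspond to $P=n_1^3+n_1n_2^2$ and $P=n_1^3-3n_1n_2^2$. The Hessians are $12v_1^2-4v_2^2$ and $-36(v_1^2+v_2^2)$, so \eqref{eq:hyp} holds. In both cases the only flat line is $n_1=0$, which carries the stationary solutions that do not depend on $x_1$. For the first equation, the failure of the usual periodic Strichartz estimate for unrestricted data was noted in \cite{LPRT19}. A dyadic decomposition in frequency shows that these stationary solutions are the only obstruction.

\begin{corollary}\label{cor:pde}
Let $u$ solve either equation in \eqref{eq:pde} on $\T^2$, with initial data $f$ satisfying $\int_\T f(x_1,x_2)\,dx_1=0$. Then for $2\le p\le\infty$ and $s>\max(0,1-\frac5p)$,
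\[
\|u\|_{L^p(\T^2\times[0,1])}\lesssim_{p,s}\|f\|_{H^s(\T^2)}.
\]
The estimate fails for $s<\max(0,1-\frac5p)$.
\end{corollary}

Our method also gives new information on the Airy equation.

\begin{theorem}\label{thm:airy}
Let $N\ge2$ and $u(x,t)=\sum_{|n|\le N}a_ne(nx+n^3t)$. Then
\[
\|u\|_{L^{10}_t(\T;L^5_x(\T))}\lesssim(\log N)^{1/2}\|\aaa\|_{\ell^2}.
\]
\end{theorem}

The pair $(p,q)=(10,5)$ lies on the scaling line $\frac3p+\frac1q=\frac12$. Interpolate with $L^\infty_tL^2_x$, and apply the inequalities of H\"older and Bernstein in $x$. This gives the optimal bound $N^\epsilon(1+N^{1/2-3/p-1/q})$ in $L^p_tL^q_x$ for all $p\ge10$ and $q\ge2$. The case $p=q=10$ is the theorem of Hughes and Wooley.

\begin{remark}
We state what is not proved here. Among forms without repeated factors, \eqref{eq:hyp} excludes those that can be diagonalized over $\Q$. For $P=\alpha n_1^3+\beta n_2^3$ with $\alpha\beta\ne0$, Theorem~\ref{thm:airy} and Cauchy--Schwarz in $t$ give \eqref{eq:main} for product sequences $a_n=a'_{n_1}a''_{n_2}$. We do not obtain it for general sequences. We also do not remove the factor $N^\epsilon$ from \eqref{eq:main}, and we do not prove Bourgain's $L^8$ conjecture.
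\end{remark}

\subsection{Strategy of the proof of the main theorem}

We start from the idea behind \cite{DFGGL26}, which is an exact arithmetic form of the high-low method of \cite{GMW24,GLY23}. Split an exponential sum $F$ according to the residue of the frequency modulo $q$, and let $G$ be the sum of the squared moduli of the pieces. Then $G$ is constant on the cosets of the group of $q$-torsion points. Large values of $F$ occur only on cosets where $G$ is well above its mean. On these cosets one bounds $|F|^4$ by $G^2$, so one pays only for the \emph{variance} of $G$.

Suppose that $F$ is spread evenly over $M$ residue classes, and that $\|F\|_{L^2}=1$. At height $R$ we may take $M$ close to $R^2$. For the parabola the variance is $M^{-1}$ and the local $L^4$ estimate loses nothing, which leads to the exponent $6$. For a surface the local estimate loses $M^{1/2}$. For the paraboloid the variance can be as large as $M^{-1/2}$, because many chords are translates of each other, and nothing beyond $L^4$ results. On our cubic surfaces, the integer translates of a chord correspond to integer points on a central conic, and there are very few of those. So the variance is again about $M^{-1}$, and we get
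\[
R^4\,|\{|F|>R\}|\lesssim N^\epsilon M^{1/2}M^{-1}\approx N^\epsilon R^{-1}.
\]

We also replace the moduli $3^j$ of \cite{DFGGL26} by products of distinct small primes. The local estimate then factors into estimates over finite fields. We lose a constant for each prime, which costs $N^\epsilon$ in total. In return we need no bilinear reduction and no pruning, and the sign of the curvature plays no role. Averages over torsion points of prime order were recently used for the squares in \cite{Sq26a}.

\medskip

To state the two main steps, we introduce the symmetric multilinear forms
\[
B_x(u,v):=\partial_u\partial_vP(x),\qquad T(u,v,w):=\partial_u\partial_v\partial_wP.
\]
They satisfy $T(v,v,v)=6C(v)$, $T(v,v,w)=2\nabla C(v)\cdot w$ and $\det T(v,\cdot,\cdot)=\Hess(v)$. Taking resultants of binary forms in $v$, define
\[
L(x):=\Res\big(C(v),B_x(v,v)\big),\qquad g_0:=\Res(2\partial_1C,2\partial_2C).
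\]
Then $L\in\Z[x_1,x_2]$ has degree at most three. Also $g_0\ne0$, because $C$ has no repeated factor.

The polynomial $P$ is affine on the line through $x$ with direction $v$ exactly when $C(v)=B_x(v,v)=0$. For each of the three complex zeros $v$ of $C$, the function $B_x(v,v)=B_0(v,v)+2\nabla C(v)\cdot x$ vanishes on a single complex line, which has direction $v$. Thus $\{L=0\}$ is a union of three complex lines. Each of them is either flat or contains at most one point of $\Z^2$. It is therefore enough to prove Theorem~\ref{thm:main} for sequences supported in
\[
\Omega_N:=\{n\in\Z^2\cap[-N,N]^2:\ L(n)\ne0\}.
\]
We may assume that $N\ge100$.

Call a prime $\ell$ \emph{good} if $\ell\nmid6g_0$ and the form $\Hess$ is not identically zero modulo $\ell$. All but finitely many primes are good. Let $\mathcal P$ be the shortest initial segment of the good primes such that
\begin{equation}\label{eq:primes}
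\prod_{\ell\in\mathcal P}\ell>2N\max_{n\in\Omega_N}|L(n)|.
\end{equation}
Write $J=\#\mathcal P$ and $\ell_*=\max\mathcal P$. The right side of \eqref{eq:primes} is $O(N^4)$. So Chebyshev's estimates give $J\lesssim\log N/\log\log N$, and
\begin{equation}\label{eq:small}
\ell_*\lesssim\log N,\qquad D^J\lesssim_{D,\epsilon}N^\epsilon\quad\text{for every fixed }D\ge1.
\end{equation}

Let $M\ge1$. A sequence $\bbb$ supported in $\Omega_N$, with $\|\bbb\|_{\ell^2}\le1$, is called \emph{$M$-regular} if there is a product $q$ of distinct primes of $\mathcal P$ (possibly $q=1$) such that:
\begin{enumerate}
\item[(R1)] $L(n)$ is coprime to $q$ for all $n\in\supp\bbb$;
\item[(R2)] $\supp\bbb$ meets at most $M$ residue classes of $\Z^2$ modulo $q$;
\item[(R3)] $\sum_{n\equiv r\,(q)}|b_n|^2\le\ell_*^2/M$ for every residue class $r$.
\end{enumerate}

\begin{proposition}\label{prop:decomp}
Let $M\ge1$, and let $\aaa$ be supported in $\Omega_N$ with $\|\aaa\|_{\ell^2}=1$. Then $\aaa$ is the sum of a sequence $\bbb_0$ with $\|\bbb_0\|_{\ell^1}\le M^{1/2}$ and at most $4^J$ sequences that are $M$-regular.
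\end{proposition}

\begin{proposition}\label{prop:level}
There is a number $\nu=\nu(N)$, with $1\le\nu\lesssim_\epsilon N^\epsilon$, such that for every $M\ge1$ and every $M$-regular $\bbb$,
\[
\int_{\{|\Ext\bbb|^2>4\nu M\}}|\Ext\bbb|^4\lesssim_\epsilon N^\epsilon M^{-1/2}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\aaa$ be supported in $\Omega_N$ with $\|\aaa\|_{\ell^2}=1$. Since $|\Ext\aaa|\le2N+1$, there are $O(\log N)$ dyadic heights to consider. So it suffices to show that
\begin{equation}\label{eq:weak}
|\{|\Ext\aaa|>R\}|\lesssim_\epsilon N^\epsilon R^{-5},\qquad R\ge1.
\end{equation}
Put $K=4^J+1$ and $M=R^2/(4\nu K^2)$. If $M<1$, then $R\lesssim_\epsilon N^\epsilon$ by \eqref{eq:small}, and \eqref{eq:weak} is trivial.

Otherwise, apply Proposition~\ref{prop:decomp}. We have $|\Ext\bbb_0|\le M^{1/2}\le R/K$ everywhere. Hence, at each point where $|\Ext\aaa|>R$, one of the regular pieces $\bbb$ satisfies $|\Ext\bbb|>R/K=(4\nu M)^{1/2}$. By Proposition~\ref{prop:level},
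\[
|\{|\Ext\aaa|>R\}|\lesssim_\epsilon K\,(K/R)^4N^\epsilon M^{-1/2}=2\nu^{1/2}K^6N^\epsilon R^{-5}.
\]
Together with \eqref{eq:small}, this proves \eqref{eq:weak}.
\end{proof}

Section~\ref{sec:decomp} contains the proof of Proposition~\ref{prop:decomp}. In Section~\ref{sec:level} we deduce Proposition~\ref{prop:level} from three key lemmas, which occupy Sections~\ref{sec:I}--\ref{sec:III}. Theorem~\ref{thm:airy} is proved in Section~\ref{sec:airy}.

\vspace{0.4cm}
\noindent{\bf Notation.}
\begin{enumerate}
\item $A\lesssim B$ means that $A\le cB$ for a constant $c$, which may depend on $P$ and on any subscripts. The value of $\epsilon>0$ may change from line to line.
\item We write $z=(x,t)\in\T^3$ and $\gamma(n)=(n,P(n))$, so that $\Ext\aaa(z)=\sum_na_ne(\gamma(n)\cdot z)$.
\item $\Gamma_q:=(q^{-1}\Z/\Z)^3$ is the group of $q$-torsion points of $\T^3$, and $\E_qV(z):=q^{-3}\sum_{w\in\Gamma_q}V(z+w)$.
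\item A vector of $\Z^2$ is \emph{primitive} if its coordinates are coprime.
\end{enumerate}

\section{Proof of Proposition \ref{prop:decomp}}\label{sec:decomp}

We refine the residue classes one prime at a time, and stop when a class becomes light. Measuring the scale of a piece by what it contains, rather than by its size, is in the spirit of \cite{CDW26}.

Put $\mu=\ell_*^2/M$, and let $\bbb_0$ be the restriction of $\aaa$ to $\{n:|a_n|^2>\mu\}$. Then
\[
\|\bbb_0\|_{\ell^1}\le\mu^{-1/2}\|\aaa\|_{\ell^2}^2\le M^{1/2}.
\]
Sort the remaining points $n\in\Omega_N$ according to the set $\{\ell\in\mathcal P:\ell\nmid L(n)\}$. This gives at most $2^J$ parts. Fix a nonempty part $A$, let $\ell_1,\dots,\ell_m$ be the corresponding primes, and put $q_0=1$ and $q_j=\ell_1\cdots\ell_j$. For $n\in A$, the product of the other primes of $\mathcal P$ divides the nonzero integer $L(n)$. So $q_m>2N$ by \eqref{eq:primes}, and distinct points of $A$ are incongruent modulo $q_m$.

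Call a residue class \emph{light} if the sum of $|a_n|^2$ over the points of $A$ in it is at most $\mu$, and \emph{heavy} otherwise. Every class modulo $q_m$ is light. For $0\le j\le m$, let $A_j$ be the set of $n\in A$ such that $j$ is the least index for which the class of $n$ modulo $q_j$ is light. These sets partition $A$.

We claim that $\aaa1_{A_j}$ is $M$-regular with modulus $q_j$. Properties (R1) and (R3) hold by construction, and (R2) is trivial for $j=0$. Let $j\ge1$. Each point of $A_j$ lies in a heavy class modulo $q_{j-1}$. There are at most $1/\mu$ such classes, and each of them splits into $\ell_j^2$ classes modulo $q_j$. So $A_j$ meets at most $\ell_*^2/\mu=M$ classes, which is (R2).

The total number of regular pieces is at most $(J+1)2^J\le4^J$. \qed

\section{Proof of Proposition \ref{prop:level}}\label{sec:level}
\subsection{Reduction to three key lemmas}

Consider the second difference
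\[
\delta(x;h,k):=P(x+h+k)-P(x+h)-P(x+k)+P(x).
\]
It vanishes exactly when the chord from $\gamma(x)$ to $\gamma(x+h)$ is a translate of the chord from $\gamma(x+k)$ to $\gamma(x+h+k)$. Since $P$ is cubic, Taylor's formula gives the polynomial identity
\begin{equation}\label{eq:second}
2\delta(x;h,k)=2B_x(h,k)+T(h,h,k)+T(h,k,k).
\end{equation}

An ordered pair $(n,n+h)$ of distinct points of $\Z^2$ is called \emph{degenerate} if there is a primitive $v\in\Z^2$ such that $\delta(n;h,sv)=0$ for all $s\in\mathbb R$. This means that the chord can slide along a rational line. The notion is symmetric in the two points, since $\delta(n+h;-h,k)=-\delta(n;h,k)$.

\begin{lemma}[Key Lemma I]\label{lem:I}
For each $n\in\Omega_N$, the number of $n'\in\Z^2$ such that $(n,n')$ is degenerate is $\lesssim_\epsilon N^\epsilon$.
\end{lemma}

\begin{lemma}[Key Lemma II]\label{lem:II}
For each $\xi\in\Z^3\setminus\{0\}$, the number of nondegenerate pairs $(n,n')\in\Omega_N^2$ with $\gamma(n')-\gamma(n)=\xi$ is $\lesssim_\epsilon N^\epsilon$.
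\end{lemma}

Let $\nu$ be the least number, at least $1$, that bounds all the counts in these two lemmas. Now fix an $M$-regular sequence $\bbb$ with modulus $q$, and set
\[
F:=\Ext\bbb,\qquad F_r:=\Ext\big(\bbb1_{\{n\equiv r\,(q)\}}\big),\qquad G:=\sum_{r\in(\Z/q\Z)^2}|F_r|^2.
\]
Since $P$ has integer coefficients, $\gamma(n)$ modulo $q$ depends only on $n$ modulo $q$. Therefore
\begin{equation}\label{eq:constancy}
F_r(z+w)=e(\gamma(r)\cdot w)F_r(z),\qquad w\in\Gamma_q.
\end{equation}
In particular, $G$ is constant on the cosets of $\Gamma_q$.

\begin{lemma}[Key Lemma III]\label{lem:III}
For every $z\in\T^3$,
\[
\E_q(|F|^4)(z)\lesssim_\epsilon N^\epsilon M^{1/2}G(z)^2.
\]
\end{lemma}

\subsection{Completion of the proof}

Expanding the squares gives
\[
G(z)=\sum_{n\equiv n'\,(q)}b_{n'}\overline{b_n}\,e\big((\gamma(n')-\gamma(n))\cdot z\big).
\]
Let $G^{\rm lo}$ be the contribution of the terms with $n=n'$ and of the degenerate pairs, and let $G^{\rm hi}=G-G^{\rm lo}$. By Lemma~\ref{lem:I} and the symmetry of degeneracy,
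\begin{equation}\label{eq:low}
|G^{\rm lo}|\le\sum_n|b_n|^2+\sum_{(n,n')\text{ degenerate}}\frac{|b_n|^2+|b_{n'}|^2}2\le1+\nu\le2\nu.
\end{equation}
By Parseval's identity, Cauchy--Schwarz, Lemma~\ref{lem:II} and (R3),
\begin{equation}\label{eq:high}
\int_{\T^3}|G^{\rm hi}|^2\le\nu\sum_{n\equiv n'\,(q)}|b_n|^2|b_{n'}|^2\le\frac{\nu\ell_*^2}M.
\end{equation}

Let $W:=\{G>4\nu\}$. By (R2) and Cauchy--Schwarz we have $|F|^2\le MG$, so $W$ contains $\{|F|^2>4\nu M\}$. By \eqref{eq:low}, we have $G\le2|G^{\rm hi}|$ on $W$. Since $W$ is invariant under $\Gamma_q$, Lemma~\ref{lem:III} gives
\[
\int_W|F|^4=\int_W\E_q(|F|^4)\lesssim_\epsilon N^\epsilon M^{1/2}\int_WG^2\le4N^\epsilon M^{1/2}\int_{\T^3}|G^{\rm hi}|^2.
\]
Proposition~\ref{prop:level} now follows from \eqref{eq:high} and \eqref{eq:small}. \qed

\section{Key Lemma I: Proof of Lemma \ref{lem:I}}\label{sec:I}

We will show that the direction in which a chord slides solves one of a few Thue equations, and that this direction determines the chord.

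\subsection{Two arithmetic facts}

If $F_1,F_2\in\Z[v_1,v_2]$ are binary forms, then for large $m$ both $\Res(F_1,F_2)v_1^m$ and $\Res(F_1,F_2)v_2^m$ lie in the ideal generated by $F_1$ and $F_2$. Consequently,
\begin{equation}\label{eq:res}
\gcd(F_1(v),F_2(v))\ \text{ divides }\ \Res(F_1,F_2)\qquad\text{for primitive }v.
\end{equation}
For the same reason, a prime $\ell$ divides the resultant whenever $F_1$ and $F_2$ have a common nontrivial zero over $\overline{\F}_\ell$.

\begin{lemma}\label{lem:thue}
For each integer $m\ne0$, the number of primitive $v$ with $C(v)=m$ is $\lesssim_\epsilon|m|^\epsilon$.
\end{lemma}

\begin{proof}
If $C$ is irreducible over $\Q$, the theorem of Bombieri and Schmidt \cite{BS87} bounds this number by $O(3^{1+\omega(m)})$. Here $\omega(m)$ is the number of distinct prime factors of $m$, so the bound is $\lesssim_\epsilon|m|^\epsilon$.

Otherwise $C=C_1C_2$, with integer forms of degrees one and two. The value $m_1=C_1(v)$ is a divisor of $m$. Since $C$ has no repeated factor, $C_1$ does not divide $C_2$. So the restriction of $C_2$ to the line $C_1=m_1$ has degree two, and it takes the value $m/m_1$ at most twice. The divisor bound finishes the proof.
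\end{proof}

\subsection{Completion of the proof}

Fix $n\in\Omega_N$, and let $(n,n+h)$ be degenerate with primitive direction $v$. We put $k=sv$ in \eqref{eq:second} and compare coefficients in $s$. This gives
\begin{equation}\label{eq:deg}
T(h,v,v)=0,\qquad2B_n(h,v)+T(h,h,v)=0.
\end{equation}
For each primitive $v$, fix $w$ such that $v,w$ is a basis of $\Z^2$, and set
\[
t_0:=T(v,v,v)=6C(v),\qquad t_1:=T(v,v,w),\qquad g:=\gcd(t_0,t_1).
\]
The number $g$ is also the greatest common divisor of the two components of $2\nabla C(v)$. By \eqref{eq:res} it divides $g_0$, and in particular $g\ne0$. The first equation in \eqref{eq:deg} says that
\begin{equation}\label{eq:h}
h=\lambda h_0,\qquad h_0:=\frac{t_1}gv-\frac{t_0}gw,\qquad\lambda\in\Z\setminus\{0\}.
\end{equation}

We first count the directions $v$. In the second equation of \eqref{eq:deg}, substitute \eqref{eq:h} into the first argument of each form. Using $T(v,h,v)=0$ and dividing by $\lambda$, we obtain
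\begin{equation}\label{eq:div}
\frac{t_1}g\cdot2B_n(v,v)=\frac{t_0}g\big(2B_n(w,v)+T(w,h,v)\big).
\end{equation}
If $t_0=0$, then \eqref{eq:div} gives $C(v)=B_n(v,v)=0$, which contradicts $L(n)\ne0$. So $t_0\ne0$. Since $t_0/g$ and $t_1/g$ are coprime, \eqref{eq:div} shows that $6C(v)$ divides $2gB_n(v,v)$. Hence $C(v)$ divides $g_0B_n(v,v)$, and therefore it divides $g_0\gcd(C(v),B_n(v,v))$. By \eqref{eq:res},
\[
C(v)\ \text{ divides }\ g_0L(n).
\]
The integer $g_0L(n)$ is nonzero and of size $O(N^3)$. By the divisor bound and Lemma~\ref{lem:thue}, there are $\lesssim_\epsilon N^\epsilon$ possibilities for $v$.

It remains to see that $v$ determines $\lambda$. By \eqref{eq:deg} and \eqref{eq:h},
\[
2B_n(h_0,v)+\lambda T(h_0,h_0,v)=0.
\]
The vectors $v$ and $h_0$ are linearly independent because $t_0\ne0$, and we have $T(v,h_0,v)=0$. If $T(v,h_0,h_0)$ were zero as well, then $h_0$ would lie in the kernel of $T(v,\cdot,\cdot)$. This would give $\Hess(v)=0$, contrary to \eqref{eq:hyp}. So at most one value of $\lambda$ is possible. \qed

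\section{Key Lemma II: Proof of Lemma \ref{lem:II}}\label{sec:II}

We use the following classical consequence of the divisor bound; see for instance \cite[Lemma 3.5]{VW95}. If $A_1,A_2,A_3$ are nonzero integers of absolute value at most $X$, then
\begin{equation}\label{eq:conic}
\#\{(U,V)\in\Z^2\cap[-X,X]^2:\ A_1U^2+A_2V^2=A_3\}\lesssim_\epsilon X^\epsilon.
\end{equation}

Write $\xi=(h,c)$. We may assume that $0<|h|\lesssim N$ and $|c|\lesssim N^3$, since otherwise there are no pairs to count. Each pair has the form $(n,n+h)$, where $n$ is a zero of
\[
\Phi(y):=P(y+h)-P(y)-c.
\]
This polynomial has integer coefficients of size $O(N^3)$. It has degree two, with quadratic part $Q(y)=\frac12T(h,y,y)$. The form $Q$ is nondegenerate, because $\Hess(h)\ne0$. Thus
\[
\Phi(y)=Q(y-y_0)+\Phi(y_0)
\]
for a point $y_0\in\Q^2$ whose numerators and denominators have size $N^{O(1)}$.

Suppose that $\Phi(y_0)\ne0$. We diagonalize $Q$ over $\Q$ and clear denominators. This maps the zeros of $\Phi$ in $\Omega_N$ injectively to solutions of an equation as in \eqref{eq:conic}, with $X\lesssim N^{O(1)}$. So there are $\lesssim_\epsilon N^\epsilon$ of them.

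Suppose that $\Phi(y_0)=0$, and let $n\ne y_0$ be an integer zero of $\Phi$. Then $Q(n-y_0)=0$, so $\Phi$ vanishes on the line through $y_0$ and $n$. Let $v$ be a primitive vector parallel to $n-y_0$. Then $\delta(n;h,sv)=\Phi(n+sv)-\Phi(n)=0$ for all $s$, so $(n,n+h)$ is degenerate. In this case there is at most one nondegenerate pair. \qed

\section{Key Lemma III: Proof of Lemma \ref{lem:III}}\label{sec:III}

\subsection{An energy estimate over finite fields}

The next lemma is an analogue of the energy bound behind the $\ell^{8/5}\to L^4$ estimate of Mockenhaupt and Tao \cite{MT04} for the finite field paraboloid. Its main case is a double counting argument of the type introduced by K\H{o}v\'ari, S\'os and Tur\'an \cite{KST54}.

\begin{lemma}\label{lem:energy}
Let $\ell$ be a good prime, and let $X\subset\F_\ell^2$ be a set on which $L$ does not vanish. Then the equation $\gamma(y_1)+\gamma(y_2)=\gamma(y_3)+\gamma(y_4)$ in $\F_\ell^3$ has at most $18(\#X)^{5/2}$ solutions with all $y_i\in X$.
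\end{lemma}

\begin{proof}
Put $m=\#X$. We have to count the triples $(x,h,k)$ such that $x,\,x+h,\,x+k,\,x+h+k\in X$ and $\delta(x;h,k)=0$.

\emph{Case 1: $T(h,k,k)\ne0$.} For $h\ne0$ and $c\in\F_\ell$, let
\[
X_{h,c}:=\{y\in X:\ y+h\in X,\ P(y+h)-P(y)=c\},\qquad r_{h,c}:=\#X_{h,c}.
\]
Then $\sum r_{h,c}\le m^2$. Let $u_{h,c}$ be the number of ordered pairs $(x,x+k)$ in $X_{h,c}$ with $T(h,k,k)\ne0$. The number of triples in this case is $\sum u_{h,c}$.

For such a pair, \eqref{eq:second} shows that $s\mapsto\delta(x;h,sk)$ is a polynomial of degree two. Its zeros are $0$ and $1$. So no other point of $X_{h,c}$ lies on the line through $x$ and $x+k$. Hence $X_{h,c}$ contains at least $u_{h,c}(r_{h,c}-2)$ ordered triples of non-collinear points.

Conversely, fix non-collinear points $y,\,y+k_1,\,y+k_2$. If they lie in $X_{h,c}$, then $h$ determines $c$, and
\[
\delta(y;h,k_1)=\delta(y;h,k_2)=0.
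\]
These are two equations in $h$ of degree at most two, with quadratic parts $\nabla C(h)\cdot k_1$ and $\nabla C(h)\cdot k_2$. The vectors $k_1,k_2$ are independent and $\ell\nmid g_0$, so the quadratic parts have no common nontrivial zero over $\overline{\F}_\ell$. Thus the two projective conics do not meet on the line at infinity, and they cannot share a component. By B\'ezout's theorem there are at most four solutions $h$. We conclude that
\[
\sum_{h,c}u_{h,c}(r_{h,c}-2)\le4m^3,
\]
where all the terms are nonnegative. We use this for the terms with $r_{h,c}>2+m^{1/2}$, and we use $u_{h,c}\le r_{h,c}^2$ for the others. The result is
\[
\sum_{h,c}u_{h,c}\le4m^{5/2}+(2+m^{1/2})m^2\le7m^{5/2}.
\]

\emph{Case 2: $T(h,h,k)\ne0$.} By the symmetry between $h$ and $k$, there are at most $7m^{5/2}$ such triples.

\emph{Case 3: $T(h,k,k)=T(h,h,k)=0$.} Now \eqref{eq:second} gives $B_x(h,k)=0$. There are at most $2m^2$ triples with $h=0$ or $k=0$. If $h$ and $k$ are nonzero and parallel, then $C(k)=B_x(k,k)=0$. This forces $L(x)=0$, which is excluded.

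If $h$ and $k$ are independent, then the linear form $T(h,k,\cdot)$ is zero, and so $\Hess(h)=\Hess(k)=0$. Since $\Hess$ is a nonzero quadratic form modulo $\ell$, its zero set then consists of exactly two lines, spanned by $h$ and by $k$. These lines do not depend on the triple. So the points $x$ and $x+h+k$ determine $h$ and $k$ up to order, and there are at most $2m^2$ such triples.

The three cases give at most $14m^{5/2}+4m^2\le18m^{5/2}$ triples in total.
\end{proof}

\subsection{Completion of the proof}

Fix $1\le s<8/5$. We claim that there is a constant $D_s\ge1$ with the following property. If $q$ is a product of $j$ distinct good primes, and $c=(c_r)$ is supported on the classes $r\in(\Z/q\Z)^2$ with $L(r)$ coprime to $q$, then
\begin{equation}\label{eq:tensor}
\Big(q^{-3}\sum_{w\in\Gamma_q}\Big|\sum_rc_r\,e(\gamma(r)\cdot w)\Big|^4\Big)^{1/4}\le D_s^{\,j}\|c\|_{\ell^s}.
\end{equation}

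This is trivial for $j=0$. For $j=1$, list the classes in the support in decreasing order of $|c_r|$, and let $X_i$ consist of those with rank in $[2^i,2^{i+1})$. Then $\#X_i\le2^i$, and $|c_r|\le2^{-i/s}\|c\|_{\ell^s}$ on $X_i$. By orthogonality and Lemma~\ref{lem:energy}, the part of the sum over $X_i$ has $L^4$ norm at most $18^{1/4}2^{i(5/8-1/s)}\|c\|_{\ell^s}$. Since $1/s>5/8$, these bounds are summable over $i\ge0$. This gives \eqref{eq:tensor} for $j=1$ and defines $D_s$.

For $j>1$, write $q=q'\ell$. By the Chinese remainder theorem we may write $r=(r',r'')$ and $w=w'+w''$, with $w'\in\Gamma_{q'}$ and $w''\in\Gamma_\ell$. The inner sum in \eqref{eq:tensor} becomes
\[
\sum_{r''}V_{r''}(w')\,e(\gamma(r'')\cdot w''),\qquad V_{r''}(w'):=\sum_{r'}c_{r',r''}\,e(\gamma(r')\cdot w').
\]
Apply the case $j=1$ in the variable $w''$, and then Minkowski's inequality, which is available since $s\le4$. This bounds the left side of \eqref{eq:tensor} by
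\[
D_s\Big(\sum_{r''}\|V_{r''}\|_{L^4(\Gamma_{q'})}^s\Big)^{1/s},
\]
where $\Gamma_{q'}$ carries the uniform probability measure. Induction on $j$ completes the proof of \eqref{eq:tensor}.

Now fix $z$ and take $c_r=F_r(z)$, which is allowed by (R1). By \eqref{eq:constancy}, the inner sum in \eqref{eq:tensor} equals $F(z+w)$. By (R2), at most $M':=\min(M,(2N+1)^2)$ of the $c_r$ are nonzero. H\"older's inequality therefore gives
\[
\E_q(|F|^4)(z)\le D_s^{4J}(M')^{\frac4s-2}G(z)^2.
\]
For small $\epsilon$, choose $s$ so that $\frac4s-2=\frac12+\epsilon$. Lemma~\ref{lem:III} then follows from \eqref{eq:small}. This also completes the proof of Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:airy}}\label{sec:airy}

We run the same argument for the product $u(x,t)u(x',t)$. Here a single prime suffices, and we choose it by averaging as in Gallagher's larger sieve \cite{Gal71}. The role of Lemma~\ref{lem:II} is played by the following theorem of Demeter \cite{Dem26}; see also \cite{Sq26b}. For all $X\ge2$ and all complex numbers $c_m$,
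\begin{equation}\label{eq:squares}
\Big\|\sum_{1\le m\le X}c_me(m^2t)\Big\|_{L^4(\T)}\lesssim(\log X)^{1/4}\|c\|_{\ell^2}.
\end{equation}
The divisor bound gives \eqref{eq:squares} with $X^\epsilon$ in place of the logarithm. That weaker form suffices for Theorem~\ref{thm:airy} with a loss of $N^\epsilon$.

By the triangle inequality and symmetry, we may assume that $\aaa$ is supported in $[1,N]$ and that $\|\aaa\|_{\ell^2}=1$. Let $\rho_R(t):=|\{x\in\T:|u(x,t)|>R\}|$. We will prove that
\begin{equation}\label{eq:airy-level}
\int_\T\rho_R(t)^2\,dt\lesssim(\log N)^3R^{-10},\qquad R\ge4.
\end{equation}
This is enough. Indeed, $|u|\le N^{1/2}$, so $\int|u(x,t)|^5dx\lesssim1+\sum_RR^5\rho_R(t)$, where $R$ runs over the powers of two in $[4,N^{1/2}]$. By \eqref{eq:airy-level}, the $L^2_t$ norm of the right side is $O((\log N)^{5/2})$, and the theorem follows.

\subsection{The square function}

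For a prime $\ell$, put
\[
\kappa_\ell:=\sum_{n\ne n',\ \ell\mid n-n'}|a_n|^2|a_{n'}|^2.
\]
The product of the primes dividing a nonzero difference $n-n'$ is at most $N$, so $\sum_\ell\kappa_\ell\log\ell\le\log N$. By Chebyshev's estimates, there is a prime $\ell\in(R^2/4,R^2/2]$ with $\kappa_\ell\lesssim R^{-2}\log N$. We fix this prime and note that $\ell\ge5$.

Let $u_r$ be the part of $u$ with $n\equiv r$ modulo $\ell$, and let $G=\sum_r|u_r|^2$. Then
\[
G(x,t)-1=\sum_{h\ne0,\ \ell\mid h}e(hx)\Theta_h(t),\qquad\Theta_h(t):=\sum_na_{n+h}\overline{a_n}\,e\big(((n+h)^3-n^3)t\big).
\]
We have $4((n+h)^3-n^3)=3h(2n+h)^2+h^3$. For fixed $h$, the numbers $2n+h$ that occur are distinct and lie in $[1,2N]$. Multiplication by a nonzero integer preserves the measure on $\T$, so \eqref{eq:squares} applied to $\Theta_h(4t)$ gives
\[
\|\Theta_h\|_{L^4}^2\lesssim(\log N)^{1/2}\sum_n|a_{n+h}|^2|a_n|^2.
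\]
By Parseval's identity in $x$ and the triangle inequality in $L^2_t$,
\begin{equation}\label{eq:airy-var}
\int_\T\Big(\int_\T|G-1|^2dx\Big)^2dt\le\Big(\sum_{h\ne0,\ \ell\mid h}\|\Theta_h\|_{L^4}^2\Big)^2\lesssim\kappa_\ell^2\log N\lesssim(\log N)^3R^{-4}.
\end{equation}

\subsection{Completion of the proof}

Let $\gamma_0(y)=(y_1,y_2,y_1^3+y_2^3)$ for $y\in\F_\ell^2$. If $\sigma\in\F_\ell^2$ is nonzero, then $\gamma_0(y)+\gamma_0(\sigma-y)=(\sigma,\tau)$ is an equation in $y$ of degree two, with quadratic part $3\sigma_1y_1^2+3\sigma_2y_2^2$. So it has at most $2\ell$ solutions. If $\sigma=0$, only the value $\tau=0$ occurs. By Cauchy--Schwarz, for any complex numbers $c_y$,
\[
\sum_{\xi\in\F_\ell^3}\Big|\sum_{\gamma_0(y)+\gamma_0(y')=\xi}c_yc_{y'}\Big|^2\le(2\ell+1)\|c\|_{\ell^2}^4.
\]
Take $c_y=u_{y_1}(x,t)u_{y_2}(x',t)$, and write $U(x,x',t)=u(x,t)u(x',t)$. By the analogue of \eqref{eq:constancy} and orthogonality, the left side is $\E_\ell(|U|^4)(x,x',t)$. Thus
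\[
\E_\ell(|U|^4)(x,x',t)\le3\ell\,G(x,t)^2G(x',t)^2.
\]

The set $W=\{(x,x',t):G(x,t)>2,\ G(x',t)>2\}$ is invariant under $\Gamma_\ell$. Since $|u|^2\le\ell G$ and $\ell\le R^2/2$, it contains every point at which both $|u(x,t)|$ and $|u(x',t)|$ exceed $R$. Also $G\le2(G-1)$ wherever $G>2$. Therefore
\[
R^8\int_\T\rho_R(t)^2dt\le\int_W|U|^4=\int_W\E_\ell(|U|^4)\le48\ell\int_\T\Big(\int_\T|G-1|^2dx\Big)^2dt.
\]
Now \eqref{eq:airy-var} and $\ell\le R^2/2$ give \eqref{eq:airy-level}. \qed

\end{document}
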